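# Multiple testing with the horseshoe in linear regression with correlated designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multiple testing in sparse linear regression under the default, fully Bayesian horseshoe prior, with unknown sparsity and noise level. The design is only required to have bounded sparse eigenvalues. Its columns may therefore be strongly correlated, and the number of predictors may far exceed the sample size. For each such design and all but a vanishing fraction of supports, we prove that marginal credible intervals select almost the same variables as an oracle that knows the sparsity, the noise level and, for each test, all the other coefficients. The resulting sum of the false discovery rate (FDR) and the false negative rate matches the sharp constant of the orthogonal case, and no procedure does better on average over supports. The cumulative version of the rule controls the FDR at its nominal level with optimal power. The restriction on supports cannot be removed: for some well-conditioned designs and clustered signals, the FDR of the credible interval rule tends to one.

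## 1. Introduction

The horseshoe prior [4] is a standard tool in sparse regression, where posterior sampling scales to many thousands of predictors [13]. Its posterior has no exact zeros, so variables are commonly selected by checking whether marginal credible intervals contain the origin. The question addressed here is what frequentist errors this practice incurs.

In the sparse sequence model the answer is well understood. Abraham, Castillo and Roquain [1] found the sharp minimax value of the sum of the false discovery rate (FDR) and the false negative rate (FNR). They showed that it is attained with spike-and-slab priors, whose FDR was studied in [5]. For the horseshoe, estimation and credible sets are treated in [19, 20], and sharp testing results for rules based on shrinkage factors are obtained in [16]. Banerjee, Castillo and Villers [2] recast the credible interval rule in terms of $s$-values and proved that its empirical Bayes version is sharp minimax. They also proposed the cumulative C$s$-value procedure to target a given FDR level. Their simulations suggest that both rules work in regression, with some deterioration under strong correlation. They left open the theory for regression, the corresponding optimal risk, and the effect of correlation.

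In regression, consistent Bayesian selection is known for spike-and-slab priors [6] and for continuous shrinkage priors [18]. These results require signals above a large multiple of $\sqrt{\log p/n}$. In [18] the global scale is also fixed, and so small that the prior expects less than one non-negligible coefficient. On the frequentist side, purpose-built procedures attain optimal error exponents when the Gram matrix is approximately sparse [10, 11, 12], and support recovery for designs with independent entries is studied in [15]. We are not aware of a sharp testing result for a continuous shrinkage prior in regression with correlated predictors.

Two difficulties arise. The posterior no longer factorises given the global scale. Moreover, when that scale is learnt from the data, a posterior draw may contain many sizeable coefficients on null coordinates. One therefore cannot reduce the problem to the true model.

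Our contributions are the following.

1. For every design with bounded sparse eigenvalues and almost every support, the $s$-values of the hierarchical horseshoe are close to the zero–one decisions of an oracle (Theorem 1). Signal magnitudes may vary freely.
2. We deduce the asymptotic FDR and FNR of the $s$-value procedure, and FDR control for the C$s$-value procedure (Theorem 2). A lower bound valid for every design shows that both are optimal (Theorem 3). Thus, for typical supports, correlation has no asymptotic cost.
3. We identify a mechanism by which correlation does harm. The posterior nearly minimises a best-subset criterion, and for clustered signals this can drive the FDR to one (Theorem 4).

*Outline of the paper.* Section 2 describes the setting and Section 3 states the results, which are discussed in Section 4. Theorem 1 is proved in Section 5. The other proofs are in the Appendix.

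## 2. Setting and procedures

### 2.1. Setting and notation

*Model.* We observe
$$Z=X\theta_0+\sigma_0\varepsilon,\qquad \varepsilon\sim\mathcal N(0,I_n),$$
where $X$ is a deterministic $n\times p$ matrix with columns $X_j$. Let $S$ be the support of $\theta_0$, and set
$$s=|S|,\qquad L=\log p,\qquad \zeta=\sqrt{2\log(p/s)}.$$
Let $A$ be the matrix with unit columns $a_j=X_j/\|X_j\|$, and let $G=A^\top A$. The standardised coefficients are $\beta_{0,j}=\|X_j\|\theta_{0,j}/\sigma_0$.

*Assumptions.* Fix $K>1$ and $\kappa\in(0,1]$, and put $m=\lceil sL^{20}\rceil$.

**(A)** $\ L\le s\le p^{1-1/K}$, $\ n\le p^K$, $\ \|\theta_0\|_\infty\le p^K$ and $1/K\le\sigma_0\le K$.

**(B)** $\ \sqrt n/2\le\|X_j\|\le2\sqrt n$ for all $j$, and $\kappa\|u\|^2\le\|Au\|^2\le\kappa^{-1}\|u\|^2$ whenever $\|u\|_0\le m$.

Condition (B) is the sparse Riesz condition of [22]. It allows correlations of constant order and imposes no pattern on them. Limits are taken as $p\to\infty$ along arbitrary sequences satisfying the stated assumptions, so all results are uniform.

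*Errors.* A test $\varphi\in\{0,1\}^p$ makes $|\varphi|$ rejections, of which $\mathrm{TP}$ lie in $S$. We set
$$\mathrm{FDR}=E\,\frac{|\varphi|-\mathrm{TP}}{|\varphi|\vee1},\qquad \mathrm{FNR}=1-\frac{E\,\mathrm{TP}}s,\qquad \mathcal R=\mathrm{FDR}+\mathrm{FNR}.$$

*Notation.* We write $\Phi$ for the standard normal distribution function, $\bar\Phi=1-\Phi$, and $\|\cdot\|$ for the Euclidean norm. The vector $u_U$ equals $u$ on $U$ and zero elsewhere. Positive constants $c,C$, and those implicit in $\lesssim$, depend only on $K$, $\kappa$ and the prior. Inequalities are meant for large $p$.

### 2.2. The prior and the procedures

We use the prior of [13], which is the one in the regression simulations of [2]:
$$\theta_j\mid\sigma,\tau,\lambda_j\sim\mathcal N(0,\sigma^2\tau^2\lambda_j^2),\qquad \lambda_j\sim C^+(0,1),\qquad\tau\sim C^+(0,1).$$
Here $\sigma^2$ has a fixed inverse gamma law. Nothing is truncated or tuned to $s$. Following [2], the $s$-value of coordinate $j$ is
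$$\mathsf s_j=2\min\{\Pi(\theta_j<0\mid Z),\ \Pi(\theta_j>0\mid Z)\}.$$

Fix $t\in(0,1)$. The *$s$-value procedure* $\varphi^s$ rejects $j$ when $\mathsf s_j<t$, that is, when the equal-tailed credible interval of level $1-t$ excludes zero. The *C$s$-value procedure* $\varphi^{Cs}$ rejects the $\hat k$ smallest $s$-values, with ties broken arbitrarily. Here $\hat k$ is the largest $k$ for which the $k$ smallest $s$-values have mean at most $t$, and $\hat k=0$ if there is none.

### 2.3. Scattered supports

**Definition.** A set $S$ of size $s$ is *scattered* if the following hold.

**(S1)** $|u^\top(G-I)u'|\le sL^{-8}$ for all $u,u'\in[-1,1]^p$ supported in $S$.

**(S2)** $\#\{i\in S:|(Gu)_i|>L^{-4}\}\le\|u\|_0+sL^{-7/8}$ for all $u\in\mathbb R^p$ with $\|u\|^2\le sL^5$.

The first condition says that the signal columns are nearly orthogonal on average. The second says that $k$ columns can affect little more than $k$ signals. Each signal may still be strongly correlated with null columns.

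**Proposition 1.** *Assume (A) and (B).*

*(i) A uniformly random set of size $s$ is scattered with probability tending to one.*

*(ii) Suppose the $s\times p$ submatrix $G_{S,\cdot}$ equals $P+R$, where $P_{S,S}=I$, each column of $P$ has at most one non-zero entry, and $\|Ru\|\le L^{-8}\|u\|$ whenever $\|u\|_0\le s$. Then $S$ is scattered.*

*Example (Gaussian designs).* Let the rows of $X$ be independent $\mathcal N(0,\Sigma)$, where $\Sigma$ has unit diagonal and eigenvalues bounded away from $0$ and $\infty$. Suppose $n\ge sL^{22}$. By [21, Theorem 6.1] and a union bound, with probability tending to one,
$$\max_{|U|\le k}\|G_{UU}-\Sigma_{UU}\|_{\rm op}=O(\sqrt{kL/n})\qquad\text{for }k=2s\text{ and }k=m,$$
and (B) holds. If $\Sigma=I$, part (ii) shows that every support is scattered.

If $\Sigma_{jk}=\rho^{|j-k|}$ with $\rho\in(0,1)$, every support whose gaps are at least $d=C_\rho\log L$ is scattered. Indeed, let $P$ keep in column $j$ of $\Sigma_{S,\cdot}$ only the entry of the signal nearest to $j$. The remaining entries have row and column sums $O(\rho^{d/2})$.

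## 3. Main results

### 3.1. The $s$-values imitate an oracle

A statistician who knew $\sigma_0$ and all coefficients but the $j$th would test $\theta_{0,j}=0$ using
$$x_j=\beta_{0,j}+a_j^\top\varepsilon\sim\mathcal N(\beta_{0,j},1).$$
If $s$ were known too, the natural rule would be to reject when $|x_j|>\zeta$.

**Theorem 1.** *Assume (A) and (B), and suppose that either*

*(a) $S$ is scattered, or*

*(b) $S$ is arbitrary and $\min_{i\in S}|\beta_{0,i}|\ge2\zeta/\sqrt\kappa$.*

*Then for every $\delta>0$,*
$$\frac1s\,\#\Big\{1\le j\le p:\ \big|\mathsf s_j-\mathbf 1\{|x_j|\le\zeta\}\big|>\delta\Big\}\longrightarrow0\quad\text{in probability.}$$

The number of exceptions among all $p$ coordinates is thus small compared with $s$. In case (a), the signals may be any mixture of very strong, borderline and undetectable ones.

*Remark (other priors).* The proof uses the law of $\lambda_j$ only through $P(\lambda_j>y)\asymp1/y$ as $y\to\infty$. The upper bounds of this section therefore also hold for the Cauchy and Strawderman–Berger priors, among others.

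### 3.2. False discoveries and power

As in [1], define
$$\Lambda=\frac1s\sum_{i\in S}\bar\Phi(|\beta_{0,i}|-\zeta).$$

**Theorem 2.** *Under the assumptions of Theorem 1, suppose that $\limsup\Lambda<1$. Then*
$$\mathrm{FDR}(\theta_0,\varphi^s)=o(1),\qquad \mathrm{FNR}(\theta_0,\varphi^s)=\Lambda+o(1),$$
$$\mathrm{FDR}(\theta_0,\varphi^{Cs})\le t+o(1),\qquad \mathrm{FNR}(\theta_0,\varphi^{Cs})\le\Lambda+o(1).$$
*If $\Lambda\to0$, then $\mathrm{FDR}(\theta_0,\varphi^{Cs})\to t$.*

Even for the identity design, this covers two cases that are left as conjectures in [2], namely the hierarchical prior and the C$s$-value procedure, in the range of sparsity given by (A).

### 3.3. Optimality

Fix $b\in\mathbb R$. Let $\Theta(S,b)$ be the set of $\theta_0$ with support $S$ such that $\|\theta_0\|_\infty\le p^K$ and $|\beta_{0,i}|\ge\zeta+b$ on $S$. Let $\theta^S$ be its element with $\beta_{0,i}=\zeta+b$ on $S$. We write $E_S$ for the average over all supports of size $s$.

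**Theorem 3.** *Assume (A) and (B). Then*
$$\inf_\varphi E_S\sup_{\theta_0\in\Theta(S,b)}\mathcal R(\theta_0,\varphi)=\bar\Phi(b)+o(1)=E_S\sup_{\theta_0\in\Theta(S,b)}\mathcal R(\theta_0,\varphi^s).$$
*The infimum is over all tests, including those that know $s$, $b$ and $\sigma_0$. Moreover,*
$$E_S\big|\mathrm{FDR}(\theta^S,\varphi^{Cs})-t\big|\to0,\qquad E_S\big|\mathrm{FNR}(\theta^S,\varphi^{Cs})-\bar\Phi(b)\big|\to0.$$

The lower bound does not use the eigenvalue condition. Its proof also shows that no test making at most $\zeta s$ rejections has average FNR below $\bar\Phi(b)-o(1)$. In this sense $\varphi^{Cs}$ has optimal power. If every support is scattered, $E_S$ can be replaced by $\max_S$ in the first display, which then gives the minimax risk.

*Remark (the cost of correlation).* The constant $\bar\Phi(b)$ is that of the sequence model [1] and does not depend on $G$. By contrast, the least squares estimate of $\beta_{0,j}$ has variance $(G^{-1})_{jj}$. For autoregressive correlation this equals $(1+\rho^2)/(1-\rho^2)$ away from the endpoints. The horseshoe avoids this inflation.

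### 3.4. Clustered signals

**Theorem 4.** *Let $\kappa\le1/8$, $n=p$ and $\sigma_0=1$, and let $s$ be even with $L\le s\le p^{1-1/K}$. There are a design satisfying (B), with all eigenvalues of $G$ in $[\kappa,2]$, and a vector $\theta_0$ with $\beta_{0,i}=\zeta/\sqrt{8\kappa}$ on its support, such that*
$$\mathrm{FDR}(\theta_0,\varphi^s)\to1,\qquad\mathrm{FNR}(\theta_0,\varphi^s)\to1,\qquad\liminf\mathrm{FDR}(\theta_0,\varphi^{Cs})\ge1-t.$$

The signals here can be any fixed multiple of the detection threshold. So the scattering condition cannot be dropped from case (a) of Theorem 1, and the order $\zeta/\sqrt\kappa$ in case (b) is sharp. In the example, one null column is close to the sum of two signal columns. The posterior pays about $\zeta^2$ per active coefficient and prefers that single column.

## 4. Discussion

The effect of correlation on the horseshoe depends on the position of the signals. Correlation between a signal and its null neighbours is asymptotically harmless. Errors can arise when a few columns imitate a larger number of signals. Proposition 2 below, which holds for every support, relates the posterior to the best-subset criterion responsible for this. The study of typical supports goes back at least to the analysis of the lasso in [3].

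The results have several limitations. They are asymptotic, and (B) forces $n\ge s(\log p)^{20}$, with an exponent that we have not optimised. The FDR bounds require a non-vanishing fraction of detectable signals. Equicorrelated designs violate the upper bound in (B) and are not covered. Gaussian graphical models, also considered in [2], remain open.

## 5. Proof of the first main result

### 5.1. Outline

The proof has five steps.

1. We localise the posterior up to powers of $L$.
2. We split each draw into a part that interacts with the signals and an almost orthogonal remainder. The first part has few possible supports.
3. The likelihood then factorises. The first factor is governed by a best-subset criterion. The second has expectation one, so the remainder can be studied under the prior.
4. We show that near-minimisers of the criterion agree with the oracle.
5. We pass to $s$-values through one-dimensional conditional posteriors.

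### 5.2. Preliminaries

Put $Y=Z/\sigma_0=A\beta_0+\varepsilon$, $\xi=A^\top\varepsilon$ and $\beta_j=\|X_j\|\theta_j/\sigma_0$. From now on $\sigma$ stands for $\sigma/\sigma_0$, and $\nu=\sqrt n\,\sigma\tau$. Given $(\nu,\sigma)$, the $\beta_j$ are independent under the prior. Their densities $h_{j,\nu}$ are horseshoe densities of scale $\nu\|X_j\|/\sqrt n$. These are even and decreasing on $(0,\infty)$. For $\nu\le1/4$, the bounds of [4, Theorem 1] give
$$\frac{c\nu}{(1+|r|)^2}\le h_{j,\nu}(r)\le\frac{C\nu}{r^2},\qquad\int(|r|\wedge1)h_{j,\nu}(r)\,dr\lesssim\nu\log(1/\nu).\tag{1}$$

Note that $\zeta^2\asymp L$ and $n\ge m$. We use two consequences of (B):
$$\|Au\|\lesssim\|u\|+\|u\|_1/\sqrt m,\tag{2}$$
$$\#\{j:|a_j^\top g|>y\}\le\frac{\|g\|^2}{\kappa y^2}\quad\text{if the right side is less than }m.\tag{3}$$
For (2), sort the entries of $u$ and cut them into blocks of size $m$. For (3), use $\|A_U^\top g\|^2\le\|g\|^2/\kappa$ for $|U|\le m$.

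The likelihood ratio and the evidence are
$$\ell(\beta,\sigma)=\sigma^{-n}\exp\Big\{\frac{\|\varepsilon\|^2}2-\frac{\|Y-A\beta\|^2}{2\sigma^2}\Big\},\qquad D=\int\ell\,d\Pi.$$
For fixed $(\beta,\sigma)$ we have $E\ell(\beta,\sigma)=1$. Let $w=\prod_{i\in S}(1+|\beta_{0,i}|)^{-2}$.

**Lemma 1.** *For every $Y$ and every $\gamma$ with $\|\gamma\|_0\le s$ and $\|\gamma-\beta_0\|_1\le sL^4$,*
$$D\ge w\exp\Big\{-\tfrac12\big(\|Y-A\gamma\|^2-\|\varepsilon\|^2+\zeta^2\|\gamma\|_0\big)-Cs\log L\Big\}.$$

*Proof.* Let $B$ be the support of $\gamma$. Define a probability measure $\mu$ as follows. The pair $(\nu,\sigma^{-2})$ is uniform on $[s/p,2s/p]\times[1-n^{-1/2},1+n^{-1/2}]$. Given this pair, the $\beta_j$ are independent. They are uniform on $[\gamma_j-1,\gamma_j+1]$ for $j\in B$, and follow the prior conditioned on $[-1,1]$ for $j\notin B$.

The prior density of $(\nu,\sigma^{-2})$ on the rectangle is at least $c/\sqrt n$. By (1), $\Pi\ge\alpha\mu$ with
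$$\alpha=p^{-C}(1-Cs/p)^p\prod_{j\in B}\frac{cs}{p(1+|\gamma_j|)^2}\ \ge\ w\,e^{-\zeta^2|B|/2-Cs\log L}.$$
Here we used $s\ge L$, the inequality $1+|\gamma_j|\le(1+|\beta_{0,j}|)(1+|\gamma_j-\beta_{0,j}|)$, and concavity of the logarithm.

Under $\mu$, the variable $\sigma^{-2}$ has mean one, is independent of $\beta$, and satisfies $nE_\mu\log\sigma^{-2}\ge-1$. Given $\nu$, the $\beta_j$ have means $\gamma_j$ and variances summing to $O(s)$. Jensen's inequality gives
$$\log\int\ell\,d\mu\ge-\tfrac12(\|Y-A\gamma\|^2-\|\varepsilon\|^2)-Cs.\qquad\square$$

### 5.3. Step 1: localisation

Write $u=\beta-\beta_0$ and $\nu_+=(s/p)L^2$. Define
$$\mathcal U=\{u:\|u\|^2\le sL^5,\ \|u\|_1\le sL^4\},\qquad\Omega=\{u\in\mathcal U,\ \nu\le\nu_+,\ |\sigma^2-1|\le L^{-8}\}.$$
The event
$$T_0=\big\{\|\xi\|_\infty\le2\sqrt L,\ \ |\|\varepsilon\|^2-n|\le\sqrt{ns}\,L\big\}$$
has probability tending to one.

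**Lemma 2.** $E\,\Pi(\Omega^c\mid Y)\to0$.

*Proof.* We use a prior mass argument as in [9]. Lemma 1 with $\gamma=\beta_0$, together with (A), gives $D\ge e^{-CsL}$. Hence
$$E[\mathbf 1_{T_0}\Pi(\Omega^c\mid Y)]\le e^{CsL}P^*(\Omega^c\cap T_0).$$
Under $P^*$ the parameters are drawn from the prior and $Y=A\beta+\sigma\varepsilon'$, with $\varepsilon'$ standard normal. We keep the definition $\varepsilon=Y-A\beta_0$, so that $\varepsilon=Au+\sigma\varepsilon'$. It suffices to bound the last probability by $e^{-csL^{5/4}}$.

Suppose first that $\nu>\nu_+$. The conditional standard deviation of $\beta_j$ given $\lambda_j$ exceeds $5\sqrt L/\kappa$ with probability at least $c(s/p)L^{3/2}$. So, except with probability $e^{-csL^{3/2}}$, this happens on a set $U$ of $k=\lceil sL^{5/4}\rceil$ coordinates. Given all the scales, $A_U^\top\varepsilon$ is then Gaussian with covariance at least $(25L/\kappa^2)G_{UU}^2\succeq25L\,I$. Bounding its density, the conditional probability of $T_0$ is at most $\{4/(5\sqrt{2\pi})\}^k\le e^{-k}$.

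Now suppose that $\nu\le\nu_+$. By (1), Chernoff's bound and Gaussian tail bounds, except with probability $e^{-csL^2}$,
$$\sum_j(|\beta_j|\wedge1)\lesssim sL^3,\qquad|\langle\varepsilon',Au\rangle|\le\sqrt s\,L\|Au\|,\qquad|\|\varepsilon'\|^2-n|\le\sqrt{ns}\,L.$$
The set $U=S\cup\{j:|\beta_j|>1\}$ has size $O(sL^3)$, and both $\|u_{U^c}\|_1$ and $\|u_{U^c}\|^2$ are $O(sL^3)$. By (B) and (2),
$$\|u\|\lesssim\|Au\|+\sqrt{sL^3},\qquad\|u\|_1\lesssim\sqrt{sL^3}\,\|Au\|+sL^3.$$
We also have
$$\|\varepsilon\|^2=\|Au\|^2+2\sigma\langle\varepsilon',Au\rangle+\sigma^2\|\varepsilon'\|^2\ge\sigma^2(\|\varepsilon'\|^2-sL^2),\tag{4}$$
so $\sigma\le2$ on $T_0$. On that event,
$$\|Au\|^2=\langle\xi,u\rangle-\sigma\langle\varepsilon',Au\rangle\lesssim\sqrt{sL^4}\,\|Au\|+sL^{7/2}.$$
Thus $\|Au\|^2\lesssim sL^4$, and consequently $\|u\|^2\lesssim sL^4$ and $\|u\|_1\lesssim sL^{7/2}$. The equality in (4) gives $|\sigma^2-1|\lesssim L\sqrt{s/n}+sL^4/n\lesssim L^{-9}$. The parameter therefore lies in $\Omega$. $\square$

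### 5.4. Step 2: splitting a posterior draw

Set $\eta=L^{-10}$. The next lemma is deterministic. Its stopping rule is an energy argument of the kind used in [7].

**Lemma 3.** *There is a map $u\mapsto N(u)\subset S^c$ on $\mathcal U$, depending only on $A$ and $S$, with the following properties. Write $N=N(u)$, $F=(S\cup N)^c$, $v=u_{S\cup N}$ and $f=u_F$.*

*(i) $|u_j|\ge\eta$ for $j\in N$. In particular $|N|\le sL^{14}$.*

*(ii) $|\langle Av,Af\rangle|\lesssim s$.*

*(iii) $\#\{j\in F:|u_j|>1,\ |(Gv)_j|>1/(2L)\}\lesssim sL^{-4}$.*

*(iv) The family $\mathcal N_k$ of values of $N(\cdot)$ having size $k$ satisfies $\log|\mathcal N_k|\lesssim(s+k)\log L$.*

*Proof.* Round each entry of $u$ towards zero to a multiple of $\eta$, and call the result $\hat u$. Then $\|u-\hat u\|^2\le\eta\|u\|_1$. By (2), for every index set $U$,
$$\|Au_U\|^2+\|A\hat u_U\|^2\lesssim sL^5,\qquad\|A(u-\hat u)_U\|^2\lesssim sL^{-6}.\tag{5}$$
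Start from $N_0=\emptyset$ and define
$$C_r=\{j\notin S\cup N_r:|(G\hat u_{S\cup N_r})_j|>L^{-4}\},\qquad N_{r+1}=N_r\cup(C_r\cap\operatorname{supp}\hat u).$$
By (3) and (5), $|C_r|\le sL^{14}$. Stop at the first $r$ with $\|\hat u_{C_r}\|^2\le sL^{-6}$, and put $N=N_r$. The added sets are disjoint and $\|\hat u\|^2\le sL^5$, so $r\le L^{11}$. Property (i) is clear.

Splitting $F$ into $C_r$ and its complement, and using (2), we get
$$|\langle A\hat u_{S\cup N},A\hat u_F\rangle|\lesssim\sqrt{sL^5\cdot sL^{-6}}+L^{-4}\|u\|_1\lesssim s.$$
By (5), replacing $\hat u$ by $u$ changes the inner product by $O(s)$. This proves (ii).

Consider an index $j$ counted in (iii). If $j\in C_r$, then $|\hat u_j|\ge1/2$, and there are at most $4sL^{-6}$ such indices. Otherwise $|(G(u-\hat u)_{S\cup N})_j|>1/(4L)$. By (3) and (5), there are $O(sL^{-4})$ such indices.

For (iv), encode $N$ by two lists. The first gives the integers $\hat u_j/\eta$ on $S$, then on $N_1$, then on $N_2\setminus N_1$, and so on, each in index order. The second gives the pairs $(r,q)$ such that the $q$th element of $C_r$ belongs to $N$. From these lists one recovers in turn $C_0,N_1,C_1,N_2,\dots$, and hence $N$.

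The first list consists of $s+k$ integers with absolute sum at most $sL^{14}$. It takes at most $\{2e(1+L^{14})\}^{s+k}$ values. The second is a subset of size $k$ of a set of size at most $2sL^{25}$. It takes at most $(2esL^{25}/k)^k\le e^s(2L^{25})^k$ values. $\square$

For $|U|\le m$, the variable $\kappa\|\xi_U\|^2$ is bounded by a $\chi^2$ variable with $|U|$ degrees of freedom. By (iv) and a union bound, for $C$ large the event
$$T=T_0\cap\big\{\|\xi_{S\cup N}\|^2\le C(s+k)\log L\ \text{ for all }k\text{ and all }N\in\mathcal N_k\big\}$$
has probability tending to one.

### 5.5. Step 3: comparison with best-subset selection

Define the criterion
$$Q(\gamma)=\|Y-A\gamma\|^2-\|\varepsilon\|^2+\zeta^2\,\#\{j:|\gamma_j|\ge\eta\}.$$
Call $\gamma$ *admissible* if it satisfies the conditions of Lemma 1 and its non-zero entries are at least $\eta$ in absolute value. For a parameter in $\Omega$, we use the notation $N,F,v,f$ of Lemma 3 and write $k=|N|$. Note that $f=\beta_F$ and $\beta_{S\cup N}=\beta_0+v$.

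**Proposition 2.** *Assume (A) and (B), with $S$ arbitrary. Let $\gamma$ be a possibly data-dependent vector that is admissible on $T$. Let $(y_k)$ be real numbers. For each possible $N$, let $E_N$ be a deterministic set of values of $(\beta_F,\nu)$. Put*
$$\mathcal E=\{(\beta,\nu,\sigma)\in\Omega:\ Q(\beta_{S\cup N})\ge Q(\gamma)+y_k,\ (\beta_F,\nu)\in E_N\}.$$
*Then, for a constant $C_1\ge1$,*
$$E[\mathbf 1_T\,\Pi(\mathcal E\mid Y)]\le\sum_{k\ge0}e^{C_1(s+k)\log L-y_k/2}\max_{N\in\mathcal N_k}\Pi(E_N).$$

*Proof.* Expanding $\|\varepsilon-Av-Af\|^2$ gives the identity
$$\ell(\beta,\sigma)=\ell(\beta_0+f,\sigma)\exp\Big\{-\frac{\|\varepsilon-Av\|^2-\|\varepsilon\|^2+2\langle Av,Af\rangle}{2\sigma^2}\Big\}.$$
On $T$ and $\Omega$, the numerator in the exponent is $O(sL^5)$. Replacing $\sigma^2$ by one in that exponent therefore costs $O(s)$. By Lemma 3(ii), dropping the inner product also costs $O(s)$.

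For $\nu\le\nu_+$, (1) and the inequality $1+|\beta_{0,j}|\le(1+|r|)(1+|r-\beta_{0,j}|)$ give
$$h_{j,\nu}(r)\le\frac{(s/p)^{\mathbf 1\{|r|\ge\eta\}}}{(1+|\beta_{0,j}|)^2}\,q_j(r),\qquad q_j(r)=(1+|r-\beta_{0,j}|)^2\{4h_{j,\nu}(r)+CL^2\eta^{-2}\}.$$
Recall that $s/p=e^{-\zeta^2/2}$ and $\|v\|^2\le sL^5$. It follows that
$$\ell(\beta,\sigma)\prod_{j\in S\cup N}h_{j,\nu}(\beta_j)\le\ell(\beta_0+f,\sigma)\;w\,e^{-Q(\beta_{S\cup N})/2+Cs}\prod_{j\in S\cup N}q_j(\beta_j)e^{-v_j^2/L^5}.$$
Each factor of the last product has Lebesgue integral at most $L^C$, uniformly in $\nu$.

Now fix $N$ and integrate over the part of $\mathcal E$ where $N(u)=N$. Use the lower bound on $Q(\beta_{S\cup N})$, integrate out the coordinates in $S\cup N$, and divide by the bound of Lemma 1. On $T$, this part has posterior probability at most
$$e^{C(s+k)\log L-y_k/2}\int\mathbf 1_{E_N}\,\ell(\beta_0+\beta_F,\sigma)\,d\Pi.$$
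The last integral has expectation $\Pi(E_N)$. Sum over $N$ using Lemma 3(iv). $\square$

Take $y_k=4C_1(s+k)\log L$, with no constraint $E_N$. Together with Lemma 2, this gives the following. With posterior probability tending to one in probability, the parameter lies in $\Omega$ and
$$Q(\beta_{S\cup N})\le Q(\gamma)+4C_1(s+k)\log L.\tag{6}$$

### 5.6. Step 4: near-minimisers of the criterion

Say that $i\in S$ is *misclassified* by $\beta$ in either of the following cases:

- $|x_i|\ge\zeta+L^{-1/4}$ and $\beta_i\operatorname{sgn}(x_i)<\eta$;
- $|x_i|\le\zeta-L^{-1/4}$ and $|\beta_i|\ge\eta$.

Let $W$ be the number of misclassified signals.

**Lemma 4.** *In both cases of Theorem 1 there is a vector $\gamma$, admissible on $T$, such that on $T$ and for all parameters in $\Omega$,*
$$Q(\beta_{S\cup N})-Q(\gamma)\ge cLk+cL^{1/4}W-CsL^{1/8}.$$

*Proof.* By Lemma 3(i),
$$Q(\beta_{S\cup N})=\|Av\|^2-2\langle\xi,v\rangle+\zeta^2k+\zeta^2\,\#\{i\in S:|\beta_i|\ge\eta\}.\tag{7}$$

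*Case (a).* Put $c_i=x_i^2\wedge\zeta^2$. Let $\gamma_i=x_i\mathbf 1\{|x_i|>\zeta\}$ on $S$, and $\gamma=0$ elsewhere. On $T$ we have $\|\gamma-\beta_0\|_\infty\le4\sqrt L$. So $\gamma$ is admissible, and (S1) gives
$$Q(\gamma)\le\sum_{i\in S}(c_i-\xi_i^2)+s\le\sum_{i\in S}c_i+s.$$

Define
$$J=N\cup\{i\in S:|v_i|>L^4\},\qquad H=(J\cap S)\cup\{i\in S:|(Gv_J)_i|>L^{-4}\}.$$
Since $|J\cap S|\le sL^{-3}$, (S2) gives $|H|\le k+2sL^{-7/8}$.

By (S1), $\|Av_{S\setminus H}\|^2\ge\|v_{S\setminus H}\|^2-s$ and $|\langle Av_{S\setminus H},Av_{H\setminus J}\rangle|\le s$. By the definition of $H$, we have $|\langle Av_{S\setminus H},Av_J\rangle|\le L^{-4}\|v\|_1\le s$. Using (B) on $H\cup N$, we obtain
$$\|Av\|^2\ge\|v_{S\setminus H}\|^2+\kappa\|v_{H\cup N}\|^2-5s.$$

Insert this in (7). On $S\setminus H$, use $v_i^2-2\xi_iv_i=(\beta_i-x_i)^2-\xi_i^2$. On $H\cup N$, use $\kappa v_j^2-2\xi_jv_j\ge\kappa v_j^2/2-2\xi_j^2/\kappa$. On $T$, this yields
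$$Q(\beta_{S\cup N})\ge\sum_{i\in S\setminus H}\psi_i+\sum_{i\in H}\psi_i'+\zeta^2k-C(s+k)\log L,$$
where
$$\psi_i=(\beta_i-x_i)^2+\zeta^2\mathbf 1\{|\beta_i|\ge\eta\},\qquad\psi'_i=\tfrac\kappa2v_i^2+\zeta^2\mathbf 1\{|\beta_i|\ge\eta\}.$$

Distinguishing $|\beta_i|\ge\eta$ from $|\beta_i|<\eta$ shows that $\psi_i\ge c_i-1$ always. If $i$ is misclassified, the definition gives $\psi_i\ge c_i+\zeta L^{-1/4}$. Since $x_i^2\le3(v_i^2+\beta_i^2+\xi_i^2)$, we also have
$$\psi'_i\ge\tfrac\kappa6c_i-\xi_i^2-1\ge c_i-(1-\tfrac\kappa6)\zeta^2-\xi_i^2-1.$$
Therefore
$$Q(\beta_{S\cup N})-Q(\gamma)\ge\zeta L^{-1/4}(W-|H|)+\zeta^2\{k-(1-\tfrac\kappa6)|H|\}-C(s+k)\log L.$$
The bound on $|H|$ and $\zeta^2\asymp L$ give the claim.

*Case (b).* Take $\gamma=\beta_0$, so that $Q(\gamma)=s\zeta^2$. On $T$, (B) gives
$$\|Av\|^2-2\langle\xi,v\rangle\ge\tfrac\kappa2\|v\|^2-C(s+k)\log L.$$
Let $W'$ count the $i\in S$ with $\beta_i\operatorname{sgn}(\beta_{0,i})<\eta$. Each of them has $\kappa v_i^2/2\ge3\zeta^2/2$, and every other signal contributes $\zeta^2$ to the last term of (7). Hence
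$$Q(\beta_{S\cup N})-Q(\gamma)\ge\zeta^2k+\zeta^2W'/2-C(s+k)\log L.$$
Finally, $W\le W'+\#\{i\in S:|\xi_i|\ge\zeta/2\}$, and on $T$ the last count is $O(s\log L/L)$. $\square$

Combining Lemma 4 with (6), with posterior probability tending to one,
$$k\lesssim sL^{-7/8},\qquad W\lesssim sL^{-1/8}.\tag{8}$$

We next control the remainder $f$. Put $\nu_1=(s/p)L^{3/4}$. Let $E_N$ be the set of $(f,\nu)$ with $f\in\mathcal U$ and $\nu\le\nu_+$ for which at least one of the following holds:
$$M:=\#\{j\in F:|f_j|>1,\ |((G-I)f)_j|>1/(2L)\}\ge sL^{-1/2},\tag{9}$$
$$\nu>\nu_1\quad\text{and}\quad\#\{j\in F:|f_j|\ge10\sqrt L\}\le s.\tag{10}$$

**Lemma 5.** *The prior probability satisfies $\Pi(E_N)\le e^{-csL^{1/4}}$.*

*Proof.* Condition on $\nu$. If $\nu>\nu_1$, the count in (10) is a sum of independent indicators. By (1) and $|F|\ge p/2$, its mean is at least $csL^{1/4}$. Chernoff's bound handles this event.

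For (9), let $U$ be a uniformly random subset of $F$, independent of $f$. Fix $f$ and an index $j$ counted in $M$. The sums of $G_{jl}f_l$ over $l\in U\setminus\{j\}$ and over $l\in F\setminus(U\cup\{j\})$ have the same law. They are independent of the event $\{j\in U\}$, and at least one of them exceeds $1/(4L)$ in absolute value. So with probability at least $1/4$, the index $j$ belongs to
$$B=\{j\in U:|(Gf_{F\setminus U})_j|>1/(4L)\}.$$
Consequently, with probability at least $1/8$ over $U$, the set $B$ contains at least $M/8$ of the counted indices.

If $f\in\mathcal U$, then $|B|\le CsL^7$ by (2) and (3). Given $U$ and $f_{F\setminus U}$, the set $B$ is fixed. The events $\{|f_j|>1\}$, $j\in B$, are then independent, each with probability at most $C\nu_+$. With $q=\lceil sL^{-1/2}/8\rceil$, the probability of (9) together with $f\in\mathcal U$ is therefore at most
$$8\,(CsL^7\nu_+/q)^q\le8\,(CL^{10}s/p)^q\le e^{-cs\sqrt L}.\qquad\square$$

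By Lemma 4, on $T$ every parameter in $\Omega$ satisfies $Q(\beta_{S\cup N})\ge Q(\gamma)+y_k$ with $y_k=cLk-CsL^{1/8}$. Proposition 2 and Lemma 5 then give
$$E\big[\mathbf 1_T\,\Pi(\Omega\cap\{(f,\nu)\in E_N\}\mid Y)\big]\le e^{CsL^{1/8}-csL^{1/4}}\to0.\tag{11}$$

### 5.7. Step 5: from posterior draws to $s$-values

Define
$$z_j=a_j^\top(Y-A\beta)+\beta_j=x_j-((G-I)u)_j,$$
which does not depend on $\beta_j$. Given $Y$, $\nu$, $\sigma$ and the other coordinates, $\beta_j$ has density proportional to
$$\exp\{(z_jr-r^2/2)/\sigma^2\}\,h_{j,\nu}(r).$$
Denote this conditional law by $\Pi_j$.

**Lemma 6.** *Uniformly over $\nu\le\nu_+$ and $|\sigma^2-1|\le L^{-8}$, the following hold.*

*(i) $|\Pi_j(\beta_j>0)-\Pi_j(\beta_j<0)|\le\Pi_j(|\beta_j|>1)+o(1)$ for all $z_j$.*

*(ii) $\Pi_j(|\beta_j|>1)\lesssim L^{-1/4}$ if $\nu\le\nu_1$ and $|z_j|\le\zeta+1/L$.*

*(iii) $\Pi_j(|\beta_j|\ge10\sqrt L)\le p^{-9}$ if $|z_j|\le3\sqrt L$.*

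*Proof.* Put $y=|z_j|/\sigma^2$. Integrating over $[-1,1]$, and over one of the intervals $\pm[4,5]$, shows that the normalising constant is at least $c\max(1,\nu e^{4y})$. In particular it is at least $c\sqrt\nu\,e^{2y}$.

The interval $[-1,1]$ contributes at most
$$\int_{-1}^1|\sinh(yr)|\,h_{j,\nu}(r)\,dr\lesssim ye^y\nu\log(1/\nu)$$
to the unnormalised difference in (i). The ratio is $O(\sqrt\nu\log(1/\nu))$, which proves (i).

For (ii), put $z=\zeta+1/L$ and split the integral at $z/2$. By (1),
$$\Pi_j(|\beta_j|>1)\lesssim\nu_1\int_1^\infty e^{(zr-r^2/2)/\sigma^2}\frac{dr}{r^2}\lesssim\frac{\nu_1}{z^2}\,e^{z^2/(2\sigma^2)}\lesssim L^{-1/4}.$$
For (iii), note that $z_jr-r^2/2\le-20L$ when $|r|\ge10\sqrt L$. $\square$

*Proof of Theorem 1.* Call $j\notin S$ *disturbed* if $|\beta_j|>1$ and $|z_j-x_j|>1/L$. Let $V$ be the number of disturbed indices. For $j\in F$,
$$x_j-z_j=(Gv)_j+((G-I)f)_j.$$
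By Lemma 3(iii), $V\le k+M+CsL^{-4}$. So by (8) and (11), $V\le2sL^{-1/2}$ with posterior probability tending to one.

We next show that $\nu\le\nu_1$ with posterior probability tending to one. Suppose that $\nu>\nu_1$, that (10) fails and that $V<s$. Then some $j\notin S$ has $|\beta_j|\ge10\sqrt L$ and is not disturbed. On $T$ it satisfies $|z_j|\le3\sqrt L$. By Lemma 6(iii), the posterior probability that the parameter is in $\Omega$ and such a $j$ exists is at most $p^{-8}$.

We conclude that, for a suitable $C$, the set
$$\mathcal G=\Omega\cap\{\nu\le\nu_1,\ V\le2sL^{-1/2},\ W\le CsL^{-1/8}\}$$
satisfies $\Pi(\mathcal G^c\mid Y)=o_P(1)$.

Let $\pi_j$ be the posterior probability that $\mathcal G$ holds and $j$ is disturbed or misclassified. Then $\sum_j\pi_j\lesssim sL^{-1/8}$. Hence $\pi_j\le\delta/4$ for all but $o(s)$ indices.

Since $1-\mathsf s_j=|\Pi(\beta_j>0\mid Y)-\Pi(\beta_j<0\mid Y)|$, Lemmas 2 and 6(i) give, uniformly in $j$,
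$$1-\mathsf s_j\le\Pi(|\beta_j|>1\mid Y)+o_P(1).\tag{12}$$
The following bounds are also uniform in $j$.

- If $j\notin S$ and $|x_j|\le\zeta$, then (12) and Lemma 6(ii) give $1-\mathsf s_j\le\pi_j+o_P(1)$. Here we use that the conditions of Lemma 6(ii) do not involve $\beta_j$.
- If $j\in S$ and $|x_j|\le\zeta-L^{-1/4}$, then (12) gives $1-\mathsf s_j\le\pi_j+o_P(1)$.
- If $j\in S$ and $|x_j|\ge\zeta+L^{-1/4}$, then $\mathsf s_j\le2\Pi(\beta_jx_j\le0\mid Y)\le2\pi_j+o_P(1)$.

The remaining indices are the nulls with $|x_j|>\zeta$ and the signals with $\big||x_j|-\zeta\big|<L^{-1/4}$. Their expected number is at most $2p\bar\Phi(\zeta)+CsL^{-1/4}=o(s)$. $\square$

## Appendix A. Remaining proofs

### A.1. Proof of Theorem 2

Let $\hat s=\#\{i\in S:|x_i|>\zeta\}$, so that $E\hat s=s(1-\Lambda)+o(s)$. Gebelein's inequality [8] states that functions of two jointly Gaussian variables with correlation $\rho$ have correlation at most $|\rho|$ in absolute value. It gives
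$$\operatorname{Var}\hat s\le\sum_{i,l\in S}|G_{il}|\le s\sqrt{s/\kappa}.$$
Thus $\hat s=s(1-\Lambda)+o_P(s)$, which is of order $s$.

Theorem 1 remains true with some sequence $\delta_p\to0$ in place of $\delta$. Also, only $o_P(s)$ nulls have $|x_j|>\zeta$. So, apart from $o_P(s)$ exceptions, the $s$-values are at most $\delta_p$ at these $\hat s$ signals and at least $1-\delta_p$ everywhere else. The claims on $\varphi^s$ follow by bounded convergence.

Uniformly in $k$, the sum of the $k$ smallest $s$-values is $(k-\hat s)_++O(\delta_pk)+o_P(s)$. Hence
$$\hat k=\frac{\hat s}{1-t}+o_P(s),\qquad\mathrm{TP}(\varphi^{Cs})\ge\hat s-o_P(s).\tag{13}$$
The second relation holds because, with probability tending to one, fewer than $\hat k$ of the $s$-values are at most $\delta_p$. This gives both bounds for $\varphi^{Cs}$. If $\Lambda\to0$, then also $\mathrm{TP}\le s=\hat s+o_P(s)$, so the false discovery proportion tends to $t$ in probability. $\square$

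### A.2. Proof of Theorem 3

The upper bound follows from Proposition 1(i) and Theorem 2, because $\Lambda\le\bar\Phi(b)$ on $\Theta(S,b)$ and $\mathcal R\le2$.

For the lower bound, put $\mu=\zeta+b$. Let $P_U$ be the law of $Y$ when $\beta_0=\mu\mathbf 1_U$. Given a test $\varphi$, let $\varphi'=\varphi\,\mathbf 1\{|\varphi|\le\zeta s\}$.

For $i\in S$, we have $dP_S/dP_{S\setminus\{i\}}=e^{\mu y-\mu^2/2}$, where $y=a_i^\top(Y-\mu A\mathbf 1_{S\setminus\{i\}})$ has law $\mathcal N(\mu,1)$ under $P_S$. Let $d=\zeta^{-1/2}$. When $y\le\zeta-d$, this likelihood ratio is at most $e^{(\zeta-d)^2/2}$. Hence
$$P_S(\varphi'_i=1)\le\Phi(b+d)+e^{(\zeta-d)^2/2}P_{S\setminus\{i\}}(\varphi'_i=1).$$

Average over $S$ and $i\in S$. Given $S\setminus\{i\}$, the index $i$ is uniform among the $p-s+1$ others. So the last probability averages to at most $\zeta s/(p-s+1)$, and
$$E_S\,E_{\theta^S}\mathrm{TP}(\varphi')/s\le\Phi(b+d)+C\zeta e^{-\sqrt\zeta}=\Phi(b)+o(1).\tag{14}$$
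When $|\varphi|>\zeta s$, the false discovery proportion of $\varphi$ is at least $1-1/\zeta$. Therefore $\mathcal R(\theta^S,\varphi)\ge\mathrm{FNR}(\theta^S,\varphi')-1/\zeta$, and the lower bound follows from (14).

Finally, consider $\varphi^{Cs}$ under the joint law of $S$ and the data generated from $\theta^S$. By Proposition 1(i) and (13), we have $\hat k/s\to\Phi(b)/(1-t)$ and $\mathrm{TP}/s\ge\Phi(b)-o_P(1)$. In particular $|\varphi^{Cs}|\le\zeta s$ with probability tending to one. Then (14) forces $\mathrm{TP}/s\to\Phi(b)$ in probability, which gives the last two claims. $\square$

### A.3. Proof of Theorem 4

Put $\alpha=(8\kappa)^{-1/2}\ge1$ and $\rho=(1/2-\kappa)^{1/2}$. Let $G$ be block diagonal, with $s/2$ blocks equal to
$$\begin{pmatrix}1&0&\rho\\0&1&\rho\\\rho&\rho&1\end{pmatrix}$$
and the identity elsewhere. Its eigenvalues are $1$ and $1\pm\sqrt{1-2\kappa}$, which lie in $[\kappa,2]$. Take $X=\sqrt n\,G^{1/2}$, and let $\beta_0=(\alpha\zeta,\alpha\zeta,0)$ on each block and zero elsewhere. Consider the noiseless criterion
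$$\Psi(\gamma)=\|A(\gamma-\beta_0)\|^2+\zeta^2\,\#\{j:|\gamma_j|\ge\eta\}.$$
It is a sum of contributions from the blocks and non-negative contributions from the other coordinates.

We compute the smallest contribution of one block, in units of $\zeta^2$ and up to $o(1)$. It depends on which coordinates are at least $\eta$ in absolute value:

- none: $2\alpha^2\ge2$;
- only the first, or only the second: $\alpha^2+1\ge2$;
- at least two coordinates: at least $2$;
- only the third, with a negative value: at least $2\alpha^2\ge2$;
- only the third, with a positive value: $2\alpha^2(1-2\rho^2)+1=3/2$.

Call a block *wrong* in the last case. Let $\gamma=(0,0,2\rho\alpha\zeta)$ on each block and zero elsewhere. This vector is admissible, and $Q(\gamma)=\Psi(\gamma)+o_P(sL)=(3/4+o_P(1))s\zeta^2$.

On $T$, (B) and Young's inequality give
$$Q(\beta_{S\cup N})\ge(1-L^{-1/2})\Psi(\beta_{S\cup N})-C(s+k)\sqrt L\log L.$$
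Since $\Psi(\beta_{S\cup N})\ge k\zeta^2$, inequality (6) implies $\Psi(\beta_{S\cup N})\le(3/4+o_P(1))s\zeta^2$. So, with posterior probability tending to one, all but $o(s)$ blocks of $\beta_{S\cup N}$ are wrong. In such a block the third coordinate of $\beta$ is positive, and the first two are below $\eta$ in absolute value.

By Markov's inequality, all but $o_P(s)$ blocks are wrong with posterior probability $1-o_P(1)$. In these blocks the null coordinate has $s$-value $o_P(1)$. The two signals have $s$-values $1-o_P(1)$ by (12), whose proof holds for every support.

Thus $\varphi^s$ makes at least $s/2-o_P(s)$ false discoveries and only $o_P(s)$ true ones. For $\varphi^{Cs}$, we have $\hat k\ge s/2-o_P(s)$, and the rejected $s$-values sum to at most $t\hat k$. Hence $\mathrm{TP}\le(t+o_P(1))\hat k$. $\square$

### A.4. Proof of Proposition 1

*Part (ii).* For $u,u'$ as in (S1), the bilinear form is given by $R$ and is at most $sL^{-8}$ in absolute value. Condition (S2) is trivial if $\|u\|_0>s$. Otherwise $Pu$ has at most $\|u\|_0$ non-zero entries, and $Ru$ has at most $sL^{-3}$ entries above $L^{-4}$ in absolute value.

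*Part (i), condition (S1).* We follow the decoupling and symmetrisation argument used for random submatrices in [17]. Averaging (B) over subsets of size $m$ gives
$$\sum_{j=1}^p(a_j^\top g)^2\le\frac{p\|g\|^2}{\kappa m}\qquad\text{for all }g\in\mathbb R^n.\tag{15}$$
Let $\tilde S$ contain each index independently with probability $q=2s/p$, and let $\delta_j$ be the corresponding indicators. We can couple $S$ and $\tilde S$ so that $S\subset\tilde S$ with probability tending to one. It therefore suffices to bound the supremum $\Delta$ of $|u^\top(G-I)u'|$ over $u,u'\in[-1,1]^p$ supported in $\tilde S$.

The matrix $G-I$ has zero diagonal. So $u^\top(G-I)u'=4E_U[u_U^\top Gu'_{U^c}]$ for a uniformly random subset $U$ of $\{1,\dots,p\}$. Consequently
$$E\Delta\le4\max_UE\sup_{u'}\sum_{i\in U}\delta_i|a_i^\top Au'|,$$
where $u'\in[-1,1]^p$ is now supported in $B=\tilde S\setminus U$.

Condition on $B$. By (2) and (15), for each $u'$ the sum has mean at most $Cs(\sqrt{|B|}+|B|/\sqrt m)/\sqrt m$. Let $e_i$ be independent random signs. By symmetrisation and the contraction principle [14, Theorem 4.12], the expected supremum of the centred sum is at most a constant times
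$$E\sup_{u'}\Big|\sum_{i\in U}e_i\delta_i\,a_i^\top Au'\Big|=\sum_{l\in B}E\Big|\sum_{i\in U}e_i\delta_iG_{il}\Big|\le|B|\sqrt{\frac{qp}{\kappa m}}.$$
Since $E|B|\le2s$, we get $E\Delta\lesssim s\sqrt{s/m}\le sL^{-10}$. Markov's inequality gives (S1).

*Part (i), condition (S2).* Fix $1\le k\le s$. In each coordinate subspace of dimension $k$, take a net of mesh $\sqrt{sL^{-10}}$ of the ball of radius $\sqrt{sL^5}$. The total number of net points is at most
$$\binom pk(3L^{15/2})^k\le(p/s)^ke^{Cs\log L}.$$
If $\hat u$ is the net point approximating $u$, then by (3) only $O(sL^{-2})$ indices satisfy $|(G(u-\hat u))_j|>L^{-4}/2$.

Again by (3), the set $B=\{j:|(G\hat u)_j|>L^{-4}/2\}$ has size $O(sL^{13})$. With $r=k+\lceil sL^{-7/8}/2\rceil$,
$$P(|S\cap B|\ge r)\le\Big(\frac{e|B|s}{pr}\Big)^r\le(s/p)^re^{Cs\log L}.$$
A union bound over $k$ and the nets leaves a probability of at most $\exp\{Cs\log L-csL^{1/8}\}$, which tends to zero. Outside this event, (S2) holds. $\square$
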